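\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\one}{\mathbf 1}
\newcommand{\LF}{L(\mathbb F_\infty)}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\ess}{\mathrm{ess}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ptr}{ptr}
\DeclareMathOperator{\supp}{supp}

\begin{document}

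\title{From subfactor planar algebras to continua of subfactors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every subfactor planar algebra of infinite depth, amenable or not, is the planar algebra of continuum many pairwise non-isomorphic extremal subfactors of the free group factor $\LF$, each of them again isomorphic to $\LF$.
\end{abstract}

\maketitle

\section{Introduction}

This paper has one theorem. It strengthens the main result of Kodiyalam and Sunder \cite{KdySnd}, which produces one extremal subfactor from each subfactor planar algebra.

\begin{theorem}\label{main}
Let $P$ be a subfactor planar algebra of infinite depth. There are continuum many pairwise non-isomorphic extremal subfactors $N\subseteq M$ with planar algebra $P$ and with $N\cong M\cong\LF$.
\end{theorem}

The existence of one subfactor is due to Popa \cite{Ppa}, with planar proofs in \cite{GnnJnsShl,JnsShlWlk,KdySnd}. Popa and Shlyakhtenko \cite{PpaShl} arranged that both factors are $\LF$, and Hartglass \cite{Hrt} showed that at infinite depth the planar construction already achieves this. By the isomorphism of the free group factors in \cite{OpnAI}, which we do not use, $\LF$ may be replaced in Theorem \ref{main} by any $L(\mathbb F_n)$, $n\ge2$.

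Earlier families of subfactors with a common standard invariant concern particular planar algebras. There are hyperfinite ones of group type \cite{BscNcrPpa,BrtVs} and of Temperley-Lieb type \cite{BscNcr}. Inside $\LF$, free Bogoliubov actions of $\mathbb Z$ as in \cite{HdyShl} distinguish subfactors with one diagonal planar algebra. Theorem \ref{main} needs no group or other special structure in $P$. It also covers amenable $P$, for which the hyperfinite subfactor is unique by Popa's theorem \cite{Ppa2,Ppa3}. We do not decide what happens at finite depth.

All our subfactors are obtained by adjoining operator-valued circular elements \cite{Shl} to a known one. They are told apart in two ways. For non-amenable $P$ we measure the failure of an Akemann-Ostrand property of the inclusion. The lower bound adapts an argument for $q$-Gaussian algebras from \cite{BrsCspKlsWsl}; see also \cite{DngYng}. The upper bound uses the deformation of \cite{Ppa4}, an estimate in the spirit of \cite{Avs}, and the power trick of \cite{CwlHgrHwe}. For amenable $P$ we use a linear version of slow entropy \cite{KtkThv}, bounded from below by the random matrix method of Hayes \cite{Hys}, and a separability argument of the kind introduced by Connes.

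Section 2 fixes notation and Section 3 describes the algebra in which both invariants live. Section 4 builds the towers. Sections 5 and 6, which are independent of each other, treat the non-amenable and the amenable case. Section 7 draws the conclusion.

\section{Subfactor planar algebras and their models}

Here we set up notation and collect the results that we import. From now on $P$ has infinite depth and modulus $\delta$, with the conventions of \cite{KdySnd}.

Let $\cC$ be the category whose objects are shaded rows of strings, where $\Hom(V,W)$ consists of the boxes with $V$ at the top and $W$ at the bottom. We adjoin subobjects, and direct sums of objects having the same outer shadings. Juxtaposition denotes the tensor product. The letter $X$ denotes one string, shaded as the context demands. The row of $n$ strings that is white on the left is $W_n$, so that $\End(W_n)=P_n$, and $\one=W_0$. We write $\cup_W\in\Hom(\one,W\bar W)$ for the cup, with the black unit in place of $\one$ when $W$ is black on the left.

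Closing up a box gives an unnormalised trace $\Tr$, and $d(W)=\Tr(1_W)$. Every non-zero projection has trace at least $1$. By sphericality, bending strings is isometric for $\|f\|_2^2=\Tr(f^*f)$.

Let $\Irr_k$ be the set of classes of irreducible summands of $W_{2k}$, and let $\Irr=\bigcup_k\Irr_k$. For $Y\in\Irr$ put $\mu_n(Y)=\dim\Hom(W_n,Y)$. If $\kappa\le\delta$ is the norm of the principal graph, then
\begin{equation}\label{paths}
\mu_n(Y)\le\kappa^n,\qquad \sum_Y d(Y)\mu_n(Y)=\delta^n\quad(n\text{ even}).
\end{equation}
One calls $P$ amenable if $\kappa=\delta$. For finite $F\subseteq\Irr$ put $w(F)=\sum_{Y\in F}d(Y)^2$.

A \emph{model} is a $W^*$-category $\cM$ with separable preduals, whose objects are the objects of $\cC$ that are white on the left, and whose morphism spaces $\cM(V,W)$ contain $\Hom(V,W)$. It carries the following structure.
\begin{enumerate}
\item Normal $*$-functors $L\mapsto L\otimes1_U$, which extend those of $\cC$ and are compatible with tensor products of the objects $U$. Each $L\otimes1$ commutes with each $1\otimes f$, $f\in\cC$.
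\item A faithful normal trace $\Tr$, extending that of $\cC$, which is preserved by the partial traces $\ptr(L)=(1\otimes\cup_U^*)(L\otimes1_{\bar U})(1\otimes\cup_U)$.
\end{enumerate}
The bending map $L\mapsto\widehat L=(L\otimes1)\cup_V$ is then a $\|\cdot\|_2$-isometry of $\cM(V,W)$ onto $\cM(\one,W\bar V)$. The algebras $M_k=\cM(W_k,W_k)$ form a tower.

We call $\cM$ a \emph{realisation} if this is the basic construction tower of an extremal subfactor with planar algebra $P$, and $M_0'\cap M_k=P_k$. Every such subfactor comes from a realisation: view the objects as bimodules and let $\cM(V,W)$ be the right module maps.

In a realisation, any two non-zero objects $V,W$ with the same outer shadings are linked by a finite family $v_i\in\cM(V,W)$ with $\sum v_iv_i^*=1_W$. Put $N=M_0$ and $H_Y=L^2\cM(\one,Y)$, an $N$-bimodule under $a\cdot\beta\cdot b=(a\otimes1)\beta b$. Bending identifies $L^2(M_k)$ with $H_{W_{2k}}$ up to a scalar, and its endomorphism algebra is $P_{2k}$. So the $H_Y$, $Y\in\Irr_k$, are exactly the distinct irreducible summands of $L^2(M_k)$. The bounded vectors of $H_Y$ form $\cM(\one,Y)$, its $N$-valued inner product is $\alpha^*\beta$, and its dimension is $d(Y)$. These data depend only on the subfactor.

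\begin{theorem}\label{imports}
\begin{enumerate}
\item The tower of \cite{KdySnd} is the basic construction tower of an extremal subfactor with planar algebra $P$. It is the one of \cite{GnnJnsShl} (see \cite{JnsShlWlk}), and its factors are isomorphic to $\LF$ \cite{Hrt}.
\item If $P$ is amenable, it has a realisation by hyperfinite factors \cite{HysYmg,Ppa3}. Moreover, for all $l$ and $\eps>0$ there is a finite $F\subseteq\Irr$ with $w(\partial_lF)<\eps\, w(F)$. Here $\partial_lF$ consists of those $Y\in F$ for which $W_{2l}Y$ has a summand outside $F$ \cite{HiIzm,Ppa3}.
\item \cite{Shl} Let $\psi,\psi^*$ be normal completely positive maps on a tracial von Neumann algebra $Q$, adjoint for the trace. There is a tracial extension of $Q$ generated by a $Q$-valued circular family $(z_j)$ with
\[
E(z_jqz_{j'}^*)=\delta_{jj'}\psi(q),\qquad E(z_j^*qz_{j'})=\delta_{jj'}\psi^*(q).
\]
The algebra generated by $Q$ and any $Q$-valued circular family depends only on the $Q$-bimodule that the family spans in $L^2$, functorially for isometries. For an infinite multiple of the coarse bimodule it is $Q*\LF$, and the vectors $1\otimes1$ become free circular elements.
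\end{enumerate}
\end{theorem}

Here \emph{circular} means that the $Q$-valued moments are given by the free Wick formula, in which only a $z$ and a $z^*$ are ever paired.

\section{The two-sided algebra of a subfactor}

This section describes a filtered form of Popa's symmetric enveloping algebra \cite{Ppa3}; compare \cite{CrrJnsShl}. Fix a realisation $\cM$. For $\alpha,\beta\in\cM(\one,Y)$ define a bounded operator on $L^2(N)$ by
\begin{equation}\label{action}
[\alpha,\beta]\,\xi=\alpha^*(\xi\otimes1_Y)\beta\qquad(\xi\in N).
\end{equation}
Let $\cS_k$ be the span of these operators for $Y\in\Irr_k$, and let $\cS=\bigcup_k\cS_k$. Since $[\alpha,f\beta]=[f^*\alpha,\beta]$ for $f\in\cC$, reducible $Y$ give nothing new. The axioms of a model give
\begin{gather}
[\alpha,\beta][\alpha',\beta']=[(\alpha'\otimes1)\alpha,(\beta'\otimes1)\beta],\qquad
[\alpha,\beta]^*=[\widehat{\alpha^*},\widehat{\beta^*}],\label{product}\\
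[\alpha,\beta]^*[\alpha',\beta']=[\widehat{\alpha'\alpha^*},\widehat{\beta'\beta^*}].\label{star}
\end{gather}
So $\cS$ is a $*$-algebra and $\cS_k\cS_l\subseteq\cS_{k+l}$. We will also use the estimate
\begin{equation}\label{lip}
\|[\alpha,\beta]\xi-[\alpha',\beta']\xi\|_2\le\|\xi\|\big(\|\alpha-\alpha'\|_2\|\beta\|+\|\alpha'\|\,\|\beta-\beta'\|_2\big).
\end{equation}
For $x=\sum_{Y\in\Irr}\sum_i[\alpha_{Y,i},\beta_{Y,i}]$, let $x_Y$ be the finite rank operator $\sum_i\langle\,\cdot\,,\alpha_{Y,i}\rangle\beta_{Y,i}$ on $H_Y$.

\begin{lemma}\label{twosided}
\begin{enumerate}
\item There is a bounded tracial state $\tau$ on $\cS$ with
\[
\|x\|_2^2=\tau(x^*x)=\sum_Yd(Y)^{-1}\|x_Y\|_{\HS}^2 .
\]
In particular $x$ determines the $x_Y$.
\item For any model $\widetilde\cM\supseteq\cM$, formula \eqref{action} defines a $*$-representation of $\cS$ on $L^2(\widetilde M_0)$. For $\xi,\xi'\in\widetilde M_0$ we have $\langle x\xi,\xi'\rangle=\sum_Y\tr(\Psi_Yx_Y)$, where $\Psi_Y\beta=(\xi\otimes1)\beta\xi'^*$.
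\end{enumerate}
\end{lemma}

\begin{proof}
In any model, $\langle[\alpha,\beta]\xi,\xi'\rangle=\langle(\xi\otimes1)\beta\xi'^*,\alpha\rangle$. Take $\xi=\xi'$ unitary in $N$ and apply the mean ergodic theorem on $\bigoplus_YH_Y$. A net of convex combinations of vector states then converges on $\cS$ to
\[
\tau([\alpha,\beta])=\langle p\beta,\alpha\rangle,
\]
where $p$ projects onto the space $\Hom(\one,Y)$ of central vectors.

By \eqref{star}, $\tau([\alpha,\beta]^*[\alpha',\beta'])=\langle E_\cC(\beta'\beta^*),\alpha'\alpha^*\rangle$, where $E_\cC$ projects onto the morphisms of $\cC$. For irreducible objects this vanishes unless they agree, and then equals $d(Y)^{-1}\langle\beta',\beta\rangle\langle\alpha,\alpha'\rangle$. This gives the norm formula. Since $\beta\mapsto\widehat{\beta^*}$ is antiunitary and $d(\bar Y)=d(Y)$, we get $\|x^*\|_2=\|x\|_2$. So $\tau$ is a trace.

For (2), the first line of the proof gives the coefficient formula, so the action is well defined by (1). It is a $*$-representation because \eqref{product} holds in $\widetilde\cM$.
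\end{proof}

Let $S$ be the von Neumann algebra generated by $\cS$ in the GNS representation of $\tau$, with norm $\|\cdot\|_S$. The filtration and the trace are invariants of the subfactor.

\section{The tower attached to a covariance}

We now enlarge a given realisation $\cQ$, with tower $(Q_k)$, without changing its planar algebra. In this section $H_Y$ and $\cS$ refer to $\cQ$.

A \emph{covariance} is a family $\psi=(\psi_Y)_{Y\in\Irr}$ of Hilbert-Schmidt operators on the $H_Y$ such that the functional $\varphi(x)=\sum_Y\tr(\psi_Yx_Y)$ is positive on $\cS$ and satisfies
\[
\varphi([a,1])\le\Tr(a),\qquad\varphi([1,a])\le\Tr(a)\qquad(0\le a\in Q_0).
\]

\begin{proposition}\label{tower}
For each non-zero covariance $\psi$ there is a realisation $\cM\supseteq\cQ$ with $M_k\cong Q_k*\LF$ for all $k$. It is generated by $\cQ$ and a $\cQ$-valued circular family $z_j\otimes1_W$, where $z_1,z_2,\ldots\in M_0$, and
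\[
\langle xz_j,z_{j'}\rangle=\delta_{jj'}\varphi(x)\qquad(x\in\cS).
\]
\end{proposition}

\begin{proof}
Extend $\psi$ to each $L^2\cQ(V,W)$ by bending and then decomposing $W\bar V$ into irreducibles. The extension is Hilbert-Schmidt. It commutes with $\otimes1_U$ and with composition on either side by morphisms of $\cC$, because after bending each of these operations is composition with a morphism of $\cC$.

By \eqref{star}, $\langle\psi(\beta\beta^*),\alpha\alpha^*\rangle=\varphi([\alpha,\beta]^*[\alpha,\beta])\ge0$. If $W$ is white on the right, every positive element of $\cQ(W,W)$ is a finite sum of elements $\beta\beta^*$. So $\psi$ is positive there, and tensoring with $1_X$ covers the other objects. Also $\psi(1_W)=\psi(1)\otimes1_W\le1$. Hence $\psi$ is a normal positive map on $\cQ(W,W)$, and it is completely positive since $W$ may be replaced by $W^{\oplus n}$. The same holds for its adjoint $\psi^*$.

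Adjoin endomorphisms $z_{j,W}$ of the objects $W$, with $\cQ$-valued moments given by the free Wick formula for $\psi,\psi^*$. Any computation involves finitely many objects, so Theorem \ref{imports}(3), applied to their direct sum, shows that the result completes to a tracial $W^*$-category $\cM$. For $f\in\Hom(V,W)$, bimodularity of $\psi$ gives $\|fz_{j,V}-z_{j,W}f\|_2=0$.

The rule $q\mapsto q\otimes1_U$, $z_{j,W}\mapsto z_{j,WU}$ respects the $\cQ$-valued moments. It therefore extends to a normal functor that commutes with the expectation onto $\cQ$. Partial traces preserve $\Tr$ because they do so in $\cQ$. Thus $\cM$ is a model, and the formula for $\langle xz_j,z_{j'}\rangle$ is Lemma \ref{twosided}(2).

Fix $k$. Inserting $1_W=\sum v_iv_i^*$ with $v_i\in\cQ(W_k,W)$ between the letters of a monomial, we see that $M_k$ is generated by $Q_k$ and the elements
\[
v=a^*z_{j,W}\,b,\qquad a,b\in\cQ(W_k,W).
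\]
These form a $Q_k$-valued circular family. We have $\langle q_1vq_2,v\rangle=\Tr(aq_1a^*\psi(bq_2b^*))$, and this is a normal functional on $Q_k\mathbin{\bar\otimes}Q_k^{\rm op}$ because $\psi$ is Hilbert-Schmidt. So the bimodule spanned by the family is a normal module over this $II_1$-factor. It is a sum of infinitely many isomorphic non-zero modules, one for each $j$, and hence an infinite multiple of the coarse bimodule. Therefore $M_k\cong Q_k*\LF$.

The trace preserving expectation $M_k\to M_{k-1}$ is $\delta^{-1}\ptr$. Straightening strings shows that the Jones projection $e_{k+1}\in P_{k+1}$ implements it, has expectation $\delta^{-2}$ onto $M_k$, and satisfies $M_{k+1}e_{k+1}=M_ke_{k+1}$. The span of $M_ke_{k+1}M_k$ is thus a non-zero ideal of the factor $M_{k+1}$, and so is all of it. Hence $(M_k)$ is a basic construction tower.

Finally, $L^2(M_k)\ominus L^2(Q_k)$ is a multiple of the coarse bimodule and has no $Q_0$-central vector. So $M_i'\cap M_k\subseteq Q_i'\cap Q_k$ for $i=0,1$, and the reverse inclusions follow from axiom (1). The two towers thus have the same relative commutants, traces and Jones projections. It follows that $M_0\subseteq M_1$ is extremal \cite[Corollary 4.5]{PmsPpa} and has planar algebra $P$ \cite[Theorem 2.1]{KdySnd}.
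\end{proof}

\section{Non-amenable planar algebras}

In this section we attach an exponent to every extremal subfactor, and compute it along a one-parameter family. For $x\in\cS$, let $\|x\|_\ess$ be the supremum of $\limsup_n\|x\xi_n\|_2$ over all norm bounded, weakly null sequences $\xi_n\in N$ with $\|\xi_n\|_2\le1$. Put
\[
\gamma_k=\sup\{\|x\|_\ess: x\in\cS_k,\ \|x\|_S\le1\},\qquad\gamma=\limsup_k\gamma_k^{1/k}.
\]
The number $\gamma$ is an isomorphism invariant of the subfactor.

Fix $c>0$ with $c^2\kappa<1$. We need a Fock space in which strings may cross a second kind of letter at the cost of a factor $c$. Take an alphabet consisting of \emph{string letters} and \emph{dots}. Put $q_{ij}=c$ if $i,j$ are of different kinds, and $q_{ij}=0$ otherwise. By \cite{BzjSpc}, the words span a Hilbert space $\cE$ on which the operators $\ell_i$ and $\rho_i$, which add the letter $i$ on the left and on the right, are bounded, and
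\[
\ell_i^*(i_1\cdots i_n)=\sum_t\delta_{i,i_t}\,q_{ii_1}\cdots q_{ii_{t-1}}\ i_1\cdots i_{t-1}i_{t+1}\cdots i_n .
\]
Let $D_i$ multiply the word $i_1\cdots i_n$ by $q_{ii_1}\cdots q_{ii_n}$. The following relations hold, along with their adjoints and mirror images:
\begin{equation}\label{rels}
\begin{gathered}
\ell_i^*\ell_j=\delta_{ij}+q_{ij}\ell_j\ell_i^*,\qquad \ell_i\rho_j=\rho_j\ell_i,\\
\ell_i^*\rho_j=\rho_j\ell_i^*+\delta_{ij}D_i,\qquad D_i\ell_j=q_{ij}\ell_jD_i .
\end{gathered}
\end{equation}
Let $\cE_n$ be the closed span of the words with exactly $n$ string letters. For every object $W$ of $\cC$ put
\[
\cF(W)=\bigoplus_n\Hom(X^n,W)\otimes\cE_n .
\]
Morphisms of $\cC$ act by composition. For a dot $j$ let $y_j=1\otimes(\ell_j+\ell_j^*)$. For a string letter $i$ let $s_i=\lambda_i+a_i:\cF(W)\to\cF(XW)$, where
\[
\lambda_i(f\otimes\xi)=(1_X\otimes f)\otimes\ell_i\xi,\qquad a_i(f\otimes\xi)=f^\flat\otimes\ell_i^*\xi .
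\]
Here $f^\flat$ is $f$ with its first top string bent down to the left. These operators are bounded, and $s_i^*=(\cup_X^*\otimes1)s_i$.

A \emph{left polynomial} from $V$ to $W$ is a linear combination of composites of the $s_i$, the $y_j$ and morphisms $f\otimes1$. We regard it as an operator $\cF(VU)\to\cF(WU)$ for all $U$ at once. Right polynomials are defined by reflection. Let $\Omega_V\in\cF(V\bar V)$ be $\cup_V$ tensored with the empty word.

\begin{lemma}\label{fock}
With $\Tr(L)=\langle L\Omega_V,\Omega_V\rangle$, the left polynomials between objects that are white on the left complete to a model $\cG$. We have $L^2\cG(V,W)=\cF(W\bar V)$, and right multiplication by a polynomial is a right polynomial.
\end{lemma}

\begin{proof}
Left and right polynomials commute. For generators with different letters, and for dots, this follows from \eqref{rels}. For $s_i$ and its mirror image, the two mixed commutators vanish on words containing a string letter. On the other words they are, with opposite signs, $D_i$ times the map that encloses the box in one more cup. So they cancel.

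By induction on the length of words, left polynomials applied to $\Omega_V$ give all finite combinations of words in $\cF(W\bar V)$. Right polynomials likewise give those in $\cF(VU)$. Hence $L\mapsto L\Omega_V$ is injective and has dense range.

For each generator $L:V\to W$ there is a right polynomial $L^r$ with $L\Omega_V=L^r\Omega_W$ and $(L^*)^r=(L^r)^*$. For a morphism it is the transpose, for $y_j$ the mirror image, and for $s_i$ the adjoint of the mirror image. This extends to all polynomials and gives the last assertion. It also gives
\[
\langle L'L\Omega_V,\Omega_V\rangle=\langle L'\Omega_W,(L^r)^*\Omega_V\rangle=\langle LL'\Omega_W,\Omega_W\rangle,
\]
so $\Tr$ is a faithful trace. It is preserved by partial traces since $\Omega_{VU}=(1\otimes\cup_U\otimes1)\Omega_V$. The functors $\otimes1_U$ multiply it by $d(U)$ and so extend normally.
\end{proof}

Take first a single string letter $0$ and no dots, and call the model $\cQ$. Put $s_{(n)}=\sum_t\lambda_0^{n-t}a_0^t$. Since $a_0\lambda_0=\cup_X\otimes1$, the polynomials are spanned by the $fs_{(n)}$ with $f\in\cC$. Such an element acts by joining $t$ of its top strings to those of the vector and summing over $t$. This is the product $\#$ of \cite{KdySnd}, so $\cQ$ is a realisation whose tower is that of Theorem \ref{imports}(1).

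Now adjoin dots $1,2,\ldots$. By \eqref{rels},
\[
\ell_j^*\,q\,\ell_{j'}=\delta_{jj'}\phi(q),\qquad\text{where }\ \phi(fs_{(n)})=c^nfs_{(n)},
\]
and $\ell_j^*$ kills the words without dots. So the $z_j=(y_{2j-1}+iy_{2j})/\sqrt2$ form a $\cQ$-valued circular family with $\psi=\psi^*=\phi$. By \eqref{paths}, $\|\phi_Y\|_\HS^2=\sum_nc^{2n}\mu_n(Y)<\infty$. By Lemma \ref{twosided}(2), $\phi$ is a covariance. Let $\cM\subseteq\cG$ be the realisation that Proposition \ref{tower} attaches to it. For the rest of this section, $\cS$ refers to $\cM$. Put
\[
m(n,k)=\sum_{Y\in\Irr_k}d(Y)\mu_n(Y),\qquad B(k)^2=\sum_nc^{2n}m(n,k),
\]
and $g(c)=\limsup_kB(k)^{1/k}$.

\begin{proposition}\label{exponent}
The subfactor $M_0\subseteq M_1$ has $\gamma=g(c)$.
\end{proposition}

The proof rests on two lemmas, of which the first is a Haagerup inequality. For even $p,q$ and $f\in\Hom(W_q,W_p)$, put $x_f=[s_{(p)},fs_{(q)}]$.

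\begin{lemma}\label{haagerup}
$\|x_f\|_S\le(p+1)(q+1)\|f\|_2$.
\end{lemma}

\begin{proof}
The $x_f$ span the $*$-algebra of all $[\alpha,\beta]$ with $\alpha,\beta$ polynomials in $\cQ$. It suffices to bound left multiplication on the $L^2$-space of this algebra. By Lemma \ref{twosided}(1), $\|x_f\|_2=\|f\|_2$, and different pairs $(p,q)$ give orthogonal elements.

Applying both sides to $\Omega_\one$ shows that
\[
(s_{(q')}\otimes1)s_{(q)}=\sum_j(1\otimes\cup_{X^j}\otimes1)s_{(q+q'-2j)}.
\]
By \eqref{product}, $x_fx_{f'}=\sum_{i\le p,\,j\le q}x_{f_{ij}}$. Here $f_{ij}$ is $f'\otimes f$ with the two boxes joined by $i$ adjacent bottom strings and $j$ adjacent top strings, and is zero if $f'$ has too few strings. After bending, $f_{ij}$ is a composite of the two boxes. Operator norms in $\cC$ are at most $2$-norms, so $\|f_{ij}\|_2\le\|f\|_2\|f'\|_2$. For fixed $i,j$, boxes $f'$ of different shapes give orthogonal results, and the lemma follows.
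\end{proof}

For the second lemma, double the alphabet by adding a primed copy of each letter, and call the resulting model $\widetilde\cG$. Fix $J$, and choose $L$ with $2Jc^{2L}<1$. Call the letters $0,1,\ldots,2J$ \emph{old} and all others \emph{new}. Let $\Pi$ project onto the words with only old letters. Let $\mathcal H_{p,p'}\subseteq L^2\widetilde\cG(\one,\one)$ be spanned by the words with exactly $p$ new string letters and $p'$ new dots.

\begin{lemma}\label{coefficient}
Let $\xi\in\mathcal H_{p,p'}$ be a polynomial, where $p'\ge1$ or $p\ge L$, and let $\Psi_Y\beta=(\xi\otimes1)\beta\xi^*$. Then
\[
\|\Pi\Psi_Y\Pi\|_\HS^2\le C\sum_nc^{2n}\mu_n(Y)
\]
with $C$ independent of $Y\in\Irr$.
\end{lemma}

\begin{proof}
For old polynomials $\alpha,\beta$ we have $\langle\Psi_Y\beta,\alpha\rangle=\langle(\xi\otimes1)\beta,\alpha\xi\rangle$. Both vectors on the right have exactly $p$ new string letters and $p'$ new dots. Expand left and right multiplication by $\xi$ into monomials. Then $\Pi\Psi_Y\Pi$ is a finite sum, indexed independently of $Y$, of operators
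\[
\bigoplus_nA_{Y,n}\otimes\Theta|_{\cE_n},\qquad\Theta=\Pi\,u_\rho^*u_\ell\,\Pi .
\]
Here $A_{Y,n}$ is defined on $\Hom(W_n,Y)$ and its norm is bounded independently of $Y$ and $n$. The operators $u_\ell$ and $u_\rho$ are monomials in the $\ell_i,\ell_i^*$ and in the $\rho_i,\rho_i^*$ respectively, and each raises the numbers of new letters by $(p,p')$. It suffices to show that $\|\Theta|_{\cE_n}\|_\HS\le Cc^n$.

Use \eqref{rels} to write $u_\rho^*u_\ell$ as a linear combination of products $u_1Du_2$. Here $u_1$ consists of creation operators, $u_2$ of annihilation operators, and $D$ is a product of $D_i$'s, one for each contraction of a left operator with a right one. A term survives compression by $\Pi$ only if $u_1$ and $u_2$ involve no new letter. Contractions inside $u_\ell$ do not change its excess of new creation operators. So a surviving $D$ has at least $p$ factors $D_i$ with $i$ a string letter, and at least $p'$ with $i$ a dot.

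If $p'\ge1$, then on old words $D$ is supported on the words $0^n$, where it is at most $c^n$. If $p\ge L$, then $D$ is supported on the words without string letters, and the square of its Hilbert-Schmidt norm on old words is at most $\sum_m(2Jc^{2L})^m<\infty$. The bounded operator $u_2$ changes $n$ by a fixed amount, so the required bound holds in both cases.
\end{proof}

\begin{proof}[Proof of Proposition \ref{exponent}]
We begin with $\gamma\ge g(c)$. For even $n$, let $f\in P_n$ be the projection onto the summands of $W_n$ that lie in $\Irr_k$. Then $x_f\in\cS_k$ and $\Tr(f)=m(n,k)$. The $z_j$ are orthonormal and norm bounded, and $\langle x_fz_j,z_j\rangle=c^n\Tr(f)$. By Lemma \ref{haagerup},
\[
\gamma_k\ge c^nm(n,k)^{1/2}(n+1)^{-2}.
\]
By \eqref{paths}, $m(n,k)\le\kappa^n\delta^{2k}$. So there is a constant $K$ such that, for all $k\ge1$, the terms of $B(k)^2$ with $n>Kk$ add up to at most $1/2$. Since $B(k)\ge1$, we get $B(k)^2\le2(Kk+1)^5\gamma_k^2$, as required.

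For the converse we show that $\|x\|_\ess\le g(c)^k\|x\|_S$ for $x\in\cS_k$. Let $\cM^J$ be generated by $\cQ$ and the $z_j\otimes1$ with $j\le J$. Let $\cS^J\subseteq\cS$ be the $*$-subalgebra with coefficients in $\cM^J$. Applying the trace preserving expectation onto $\cM^J$ to the coefficients of $x$ gives an element $x^J\in\cS^J\cap\cS_k$. By Lemma \ref{twosided}(1), $x^J$ is the conditional expectation of $x$ onto the weak closure of $\cS^J$ in $S$, so $\|x^J\|_S\le\|x\|_S$. By \eqref{lip}, $x^J\xi\to x\xi$ uniformly for $\xi$ in the unit ball of $N$. We may therefore assume that $x\in\cS^J$.

Each $\mathcal H_{p,p'}$ is invariant under $\cS^J$. Let $\mathcal H$ be the sum of those with $p'\ge1$ or $p\ge L$. For $\xi$ as in Lemma \ref{coefficient}, Lemma \ref{twosided} and the Cauchy-Schwarz inequality give
\[
|\langle y\xi,\xi\rangle|\le C_\xi B(l)\|y\|_2\qquad(y\in\cS^J\cap\cS_l).
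\]
Take $y=(x^*x)^n$ and $l=2kn$, extract $2n$-th roots and let $n\to\infty$. The spectral measure of $x^*x$ at $\xi$ is seen to lie below $g(c)^{2k}\|x\|_S^2$. Such $\xi$ are total in $\mathcal H$, so
\begin{equation}\label{onH}
\|x|_{\mathcal H}\|\le g(c)^k\|x\|_S .
\end{equation}

Letters of the same kind never cross. Hence the substitution $i\mapsto(\cos t)\,i+(\sin t)\,i'$, $i'\mapsto-(\sin t)\,i+(\cos t)\,i'$ is unitary on $\cE$. It defines a trace preserving automorphism $\theta_t$ of the model $\widetilde\cG$, which tends pointwise to the identity in $\|\cdot\|_2$ as $t\to0$.

Fix $0<t<\pi/2$. We claim that $(1-P_{\mathcal H})\theta_t$ is compact on $L^2\cG(\one,\one)$. It kills the words that contain a new dot. The old words of length $n$ span a finite-dimensional space, and different lengths have orthogonal images. On that space the square of the norm is at most the probability of fewer than $L$ successes in $n$ independent trials with success probability $\sin^2t$. This tends to $0$, which proves the claim.

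Now let $(\xi_n)$ be as in the definition of $\|x\|_\ess$. By \eqref{lip},
\[
\|x\xi_n\|_2=\|\theta_t(x\xi_n)\|_2\le\|x\,\theta_t(\xi_n)\|_2+\eps(t),
\]
where $\eps(t)$ is independent of $n$ and tends to $0$ with $t$. The distance from $\theta_t(\xi_n)$ to $\mathcal H$ tends to $0$. Apply \eqref{onH} and let $t\to0$.
\end{proof}

\begin{corollary}\label{nonamenable}
If $\kappa<\delta$, every number in $[1,\delta/\kappa)$ is the exponent $\gamma$ of an extremal subfactor $N\subseteq M$ with planar algebra $P$ and $N\cong M\cong\LF$.
\end{corollary}

\begin{proof}
The factors are $\LF*\LF$ by Proposition \ref{tower} and Theorem \ref{imports}(1). Each $\log B(k)$ is convex in $\log c$, and hence so is $\log g$. The bound $m(n,k)\le\kappa^n\delta^{2k}$ gives $1\le g\le\delta$ on $0<c^2<1/\kappa$, so $g$ is continuous there. Since $m(n,k)\le\delta^n$, we have $g(c)=1$ for $c^2\delta<1$. Since $m(2k,k)=\delta^{2k}$, we have $g(c)\ge c^2\delta$. Now use the intermediate value theorem.
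\end{proof}

\section{Amenable planar algebras}

When $\kappa=\delta$ the function $g$ is constant, and we need a different invariant. It asks whether the matrix entries of a tuple, in its actions on the $H_Y$, come close to spanning a space of small dimension.

Put $r=400$ and $\eps=1/100$. In any realisation $\cM$, a \emph{$(k,\eta)$-chart} consists of
\begin{itemize}
\item a non-empty set $F\subseteq\Irr_k$, and a projection $p\in N$ of trace $1/m$, where $m$ is a power of $2$;
\item for each $Y\in F$, finitely many $\zeta_{Y,i}\in\cM(\one,Y)p$ with $\sum_i\zeta_{Y,i}\zeta_{Y,i}^*=1_Y$;
\item an orthogonal projection $\Lambda$ on $\ell^2\{(Y,i,j)\}$ of rank at most $\eta m^2w(F)$.
\end{itemize}
For $u\in N$ consider the vector
\[
\mathbf u=\big(d(Y)^{1/2}\zeta_{Y,i}^*(u\otimes1)\zeta_{Y,j}\big)_{Y,i,j}\in\ell^2\{(Y,i,j)\}\otimes L^2(pNp).
\]
It satisfies $\|\mathbf u\|^2=w(F)\|u\|_2^2$. For $u_1,\ldots,u_r\in N$ put
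\[
\Delta_{k,\eta}(u_1,\ldots,u_r)=\inf\Big(\frac1{r\,w(F)}\sum_{a=1}^r\|(1-\Lambda)\mathbf u_a\|^2\Big)^{1/2},
\]
the infimum being over all $(k,\eta)$-charts. This function is preserved by isomorphisms of subfactors. It is $1$-Lipschitz for the norm $\max_a\|u_a\|_2$.

For the rest of this section $P$ is amenable, $\cQ$ is a hyperfinite realisation, and $\cS$ and $S$ refer to $\cQ$. Write $R=Q_0$ as the closure of increasing matrix algebras $R_m$ of size $m=2,4,8,\ldots$. The algebra $\cS_0$ generates $T=R\mathbin{\bar\otimes}R^{\rm op}\subseteq S$, and we put $T_m=R_m\otimes R_m^{\rm op}$. For matrices over a tracial algebra, $\tr$ denotes the sum of the normalised traces of the diagonal entries.

Give the covariances the topology of Hilbert-Schmidt convergence of each $\psi_Y$. They form a completely metrisable space. For a non-zero covariance $\psi$, write $\Delta_{k,\eta}(\psi)$ for the value of $\Delta_{k,\eta}$ at the tuple $(z_1,\ldots,z_r)$ of Proposition \ref{tower}. The main result of this section is the following.

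\begin{proposition}\label{bits}
There are pairs $(k_n,\eta_n)$ and non-zero covariances $\psi^\sigma$, $\sigma\in\{0,1\}^{\mathbb N}$, such that $\Delta_{k_n,\eta_n}(\psi^\sigma)\ge\eps$ if $\sigma_n=0$, and $\Delta_{k_n,\eta_n}(\psi^\sigma)\le\eps/2$ if $\sigma_n=1$.
\end{proposition}

We first need some notation. For each $Y$ fix elements $\xi_{Y,i}\in\cQ(\one,Y)$, $1\le i\le\lceil d(Y)\rceil$, with $\sum_i\xi_{Y,i}\xi_{Y,i}^*=1_Y$. Let $\mathcal B_F$ be the family of the elements $b=d(Y)^{1/2}[\xi_{Y,i},\xi_{Y,j}]$ with $Y\in F$. Let $e_F$ be the projection of $L^2(S)$ onto the components indexed by $F$. Formula \eqref{product} and Lemma \ref{twosided} give
\begin{equation}\label{basis}
e_F(v)=\sum_{b\in\mathcal B_F}E_T(vb^*)b,\qquad\sum_{b\in\mathcal B_F}b^*b=w(F).
\end{equation}
A covariance has a Gram matrix $G_F=[G_{bb'}]$ with entries in $L^2(T)$, defined by
\[
\tau(tG_{bb'})=\varphi(b'^*tb)\qquad(t\in\cS_0).
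\]
It is positive and depends continuously on $\psi$.

Let $\mathcal P$ be the set of positive $h\in S$ with $E_T(h)\le1$. For $h\in\mathcal P$, the functional $\tau(h\,\cdot\,)$ comes from a covariance $\psi^h$, whose components are multiples of the $h_Y^*$. Its Gram matrix is $G_F(h)=[E_T(bhb'^*)]$. By \eqref{basis}, $G_F(1)$ is a projection, so $\|G_F(h)\|\le\|h\|$.

\begin{lemma}\label{thin}
For $h\in\mathcal P$ and $0<\eta<1$, the covariance $\psi^h$ is a limit of covariances $\psi^{h'}$ with $h'\in\mathcal P$ and $\tau(\supp h')<\eta$.
\end{lemma}

\begin{proof}
The $Y$-component of $L^2(S)$ is the irreducible $T$-bimodule $H_Y\otimes\overline{H_Y}$, of dimension $d(Y)^2$. So $T\subseteq S$ is irreducible, and it has infinite index because $P$ has infinite depth. By Popa's intertwining theorem, in the form of \cite[Theorem F.12 and Corollary F.14]{BrwOzw}, there is an abelian subalgebra $A\subseteq S$ for which $L^2\langle S,e_T\rangle$ has no non-zero $A$-central vector.

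Along increasing finite partitions of unity $(p_i)$ that generate $A$, we therefore have $\sum_ip_iye_Ty^*p_i\to0$ in $L^2$ for all $y\in S$. Pairing with $x^*e_Tx$ gives
\[
\sum_i\|E_T(xp_iy)\|_2^2\to0\qquad(x,y\in S).
\]
Put $\theta=\eta/2$, and form a projection $q$ by including each $p_i$ independently with probability $\theta$. The mean of $\|E_T(x(q-\theta)y)\|_2^2$ is at most the sum just displayed. By \eqref{basis}, we obtain projections $q_n$ with $\tau(q_n)\to\theta$ such that $h_n=\theta^{-1}h^{1/2}q_nh^{1/2}$ satisfies $\|e_F(h_n-h)\|_2\to0$ for every finite $F$.

The contractions $a_n=\max(1,E_T(h_n))^{-1/2}\in T$ tend strongly to $1$. The elements $h'=a_nh_na_n$ lie in $\mathcal P$ and have support of trace at most $\tau(q_n)$. They converge as required, because $e_F$ is $T$-bimodular.
\end{proof}

\begin{lemma}\label{upper}
Let $0\ne h\in\mathcal P$ and $\tau(\supp h)<\eta/2$. Then, for all large $k$, we have $\Delta_{k,\eta}\le\eps/2$ on a neighbourhood of $\psi^h$.
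\end{lemma}

\begin{proof}
Put $q=\supp h$ and $G=G_F(q)$, so that $0\le G\le1$. By \eqref{basis},
\[
\tr G=\tau(q)w(F),\qquad\tr(G-G^2)=\sum_{b\in\mathcal B_F}\|(1-e_F)(bq)\|_2^2 .
\]
For $y\in\cS_l$, the vector $(1-e_F)(by)$ vanishes unless $b\in\mathcal B_{\partial_lF}$. Hence
\[
\tr(G-G^2)^{1/2}\le w(F)^{1/2}\|q-y\|_2+w(\partial_lF)^{1/2}\|y\|_2 .
\]
By Theorem \ref{imports}(2), we can choose $F$ so that $\tr(G-G^2)/w(F)$ is as small as we please. The projection $\Lambda=1_{[1/2,1]}(G)$ satisfies $\tr\Lambda\le2\tr G$ and $\tr((1-\Lambda)G_F(h))\le2\|h\|\tr(G-G^2)$. So for a suitable $F$,
\[
\tr\Lambda<\eta\,w(F),\qquad\tr((1-\Lambda)G_F)<(\eps/2)^2w(F)
\]
at $\psi^h$. These strict inequalities persist when $\Lambda$ is replaced by a nearby projection with entries in some $T_m$, and then on a neighbourhood of $\psi^h$.

Let $e_{st}$ be matrix units for $R_m$, and put $p=e_{11}$ and $\zeta_{Y,(i,s)}=\xi_{Y,i}e_{s1}$. Under the identification $L^2(N)=\mathbb C^{m^2}\otimes L^2(pNp)$, the algebra $T_m$ becomes the algebra of scalar matrices. So $\Lambda$ becomes a scalar projection of rank $m^2\tr\Lambda$, and $\|(1-\Lambda)\mathbf z_a\|^2=\tr((1-\Lambda)G_F)$. This is a $(k,\eta)$-chart as soon as $F\subseteq\Irr_k$.
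\end{proof}

The lower bound uses the following theorem of Belinschi and Capitaine \cite{BlnCpt}; see also \cite{ChnGrzHnd}. Let $U^{(\nu)}$ and $V^{(\nu)}$ be independent tuples of independent $\nu\times\nu$ GUE matrices, and let $s$ be a free semicircular tuple. Then the norm of any polynomial, with matrix coefficients, in $U^{(\nu)}\otimes1$ and $1\otimes V^{(\nu)}$ converges in probability to its norm at $s\otimes1$ and $1\otimes s$ in the minimal tensor product. Taking real and imaginary parts gives the same statement for Ginibre matrices and circular elements.

\begin{lemma}\label{lower}
Let $h\in\mathcal P$ with $\tau(h)>1-\eps$, and let $C\ge2\|h\|$ and $\eta\le10^{-6}/C$. Then,for every $k$, we have $\Delta_{k,\eta}\ge\eps$ on a neighbourhood of $\psi^h$.
\end{lemma}

\begin{proof}
Let $e=1_{(C,\infty)}(G_F)$. Then $\tr(eG_F(h))\le\|h\|\tr e\le\frac12\tr(eG_F)$, and so $\tr(eG_F)\le2\|G_F-G_F(h)\|_1$. Hence, on a neighbourhood of $\psi^h$, we have $\varphi(1)>1-\eps$ and
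\begin{equation}\label{tail}
\tr\big(G_F1_{(C,\infty)}(G_F)\big)<\eps^2w(F)\qquad(\emptyset\ne F\subseteq\Irr_k).
\end{equation}
Suppose that, for such a covariance, some chart gives a value less than $\eps$. After a unitary conjugation, its projection $p$ lies in some $R_m$. Write $w=w(F)$ and
\[
A_{a,Y}=[\xi_{Y,i}^*(z_a\otimes1)\xi_{Y,j}]_{i,j},\qquad U_Y=[\xi_{Y,i}^*\zeta_{Y,j}]_{i,j}.
\]
For any family $A=(A_{a,Y})$ of matrices put
\[
|A|^2=\frac1{rw}\sum_{a,Y}d(Y)\tr(A_{a,Y}^*A_{a,Y}).
\]
We let $\Lambda$ act on the entries weighted by $d(Y)^{1/2}$. The $U_Y$ are contractions with $U_Y=U_Yp$, and
\[
|U^*AU|>1-\eps,\qquad|(1-\Lambda)U^*AU|<\eps .
\]

\emph{Step 1: finite-dimensional coefficients.} By the proof of Proposition \ref{tower}, the closures of the spaces $\cS z_j$ are isomorphic normal $T$-modules. Embed each in $L^2(T)\otimes\ell^2$ in the same way. By Theorem \ref{imports}(3), this embeds $N$ in the free product of $R$ with the algebra of a free circular family $(\omega_{j,t})$. Then
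\[
bz_a=\sum_tZ_{bt}\,\omega_{a,t},
\]
where $T$ acts by left and right multiplication, and $ZZ^*=G_F$.

Replace $Z$ by $Z1_{[0,C]}(Z^*Z)$. Then keep only the first $m$ columns, and apply $E_{T_m}$ to each entry. The new coefficient matrix has norm at most $\sqrt C$. If $m$ is large, the resulting family $A'$ satisfies $|A-A'|<\eps$, by \eqref{tail}.

Since $\psi(1),\psi^*(1)\le1$, we have $\|A_{a,Y}v\|_2\le\|v\|_2$ and $\|vA_{a,Y}\|_2\le\|v\|_2$ for all matrices $v$ over $R_m$. The operations above are $R_m$-bimodular orthogonal projections, so these inequalities pass to $A'$. On the Fock space over $R_m$ we can thus write $A'_{a,Y}=l_a+(l'_a)^*$. Here the $l_a$ are contractive creation operators with mutually orthogonal ranges, and so are the $l'_a$. Consequently $\|A'_{a,Y}\|\le2$ and
\begin{equation}\label{tensor}
\Big\|\sum_aA'_{a,Y}\otimes\overline{A'_{a,Y}}\Big\|_{\min}\le4\sqrt r .
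\end{equation}
We have $|U^*A'U|>1-2\eps$ and $|(1-\Lambda)U^*A'U|<2\eps$. By Kaplansky density, and after enlarging $m$, we may suppose in these two inequalities that the $U_Y=U_Yp$ have norm less than $1$ and are polynomials in $R_m$ and the $\omega_{j,t},\omega_{j,t}^*$.

\emph{Step 2: concentration.} Let $\nu$ run through the multiples of $m$. Embed $R_m$ in the $\nu\times\nu$ matrices, and replace the $\omega_{j,t}$ by independent Ginibre matrices. Then $A'$ becomes a Gaussian family $A^{(\nu)}$. It is the image of a standard complex Gaussian vector under a linear map whose norm, with respect to $|\cdot|$, is at most $(C/(rw\nu^2))^{1/2}$. So every $1$-Lipschitz function $f$ satisfies
\begin{equation}\label{conc}
\mathbb P\big(|f(A^{(\nu)})-\mathbb Ef(A^{(\nu)})|\ge\eps\big)\le2\exp(-\eps^2rw\nu^2/C).
\end{equation}
The families with entries in $pM_\nu(\mathbb C)p$ that are fixed by $\Lambda$ form a space of complex dimension at most $r\eta w\nu^2$. Its subset $\{1-4\eps\le|t|\le2\}$ has an $\eps$-net $\mathcal N$ with at most
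\[
401^{2r\eta w\nu^2}\le\exp(12r\eta w\nu^2)
\]
elements. For $t\in\mathcal N$ let $f_t(A)=\inf|U^*AU-t|$, the infimum being over all families of contractions $U_Y$ of the appropriate size. This function is $1$-Lipschitz.

By Step 1 and the convergence of moments and norms, with probability tending to $1$ some $t\in\mathcal N$ has $f_t(A^{(\nu)})\le3\eps$. So for large $\nu$ there is one $t$ for which this event has probability at least $\frac12\exp(-12r\eta w\nu^2)$. Since $12\eta<\eps^2/C$, inequality \eqref{conc} forces $\mathbb Ef_t\le4\eps$. It then shows that $f_t(A^{(\nu)})<5\eps$ with probability tending to $1$.

\emph{Step 3: two independent samples.} Let $\widetilde A^{(\nu)}$ be an independent copy of $A^{(\nu)}$. With probability tending to $1$, there are contractions $U,\widetilde U$ for which $U^*A^{(\nu)}U$ and $\widetilde U^*\widetilde A^{(\nu)}\widetilde U$ are both within $5\eps$ of $t$. Their inner product then has real part at least
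\[
|t|^2-10\eps|t|-25\eps^2>0.8 .
\]
On the other hand, with $O_Y=U_Y\widetilde U_Y^*$, this inner product equals
\[
\frac1{rw}\sum_Yd(Y)\tr\Big(O_Y^*\sum_aA^{(\nu)}_{a,Y}\,O_Y\,(\widetilde A^{(\nu)}_{a,Y})^*\Big),
\]
and $\tr(O_Y^*O_Y)\le\lceil d(Y)\rceil\le2d(Y)$. Its modulus is therefore at most
\[
\frac2r\max_Y\Big\|\sum_aA^{(\nu)}_{a,Y}\otimes\overline{\widetilde A^{(\nu)}_{a,Y}}\Big\| .
\]
Cutting the Ginibre matrices into $m\times m$ blocks shows that the theorem of Belinschi and Capitaine applies. By \eqref{tensor}, the last bound converges in probability to a number at most $8/\sqrt r=0.4$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{bits}]
Fix a complete metric on the covariances. For each finite binary word $\sigma$ we choose an element $h_\sigma\in\mathcal P$ and a closed ball $\mathcal U_\sigma$ centred at $\psi^{h_\sigma}$. Start with $h_\emptyset=1$ and a ball on which $\varphi(1)>1-\eps$.

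Suppose that the choices have been made for the words $\sigma$ of length $n-1$. Put $C=2\max_\sigma\|h_\sigma\|$ and $\eta_n=10^{-6}/C$. Let $h_{\sigma0}=h_\sigma$. By Lemma \ref{thin}, choose $h_{\sigma1}$ with support of trace less than $\eta_n/2$, and with $\psi^{h_{\sigma1}}$ in the interior of $\mathcal U_\sigma$. Choose $k_n$ so large that Lemma \ref{upper} applies to all the $h_{\sigma1}$.

By Lemmas \ref{lower} and \ref{upper} there are balls $\mathcal U_{\sigma0},\mathcal U_{\sigma1}\subseteq\mathcal U_\sigma$, of radius at most $2^{-n}$, with $\Delta_{k_n,\eta_n}\ge\eps$ on the first and $\Delta_{k_n,\eta_n}\le\eps/2$ on the second. For an infinite word $\sigma$, let $\psi^\sigma$ be the common point of the balls attached to its initial segments.
\end{proof}

\section{The main theorem}

It remains to put the two cases together.

\begin{proof}[Proof of Theorem \ref{main}]
If $P$ is not amenable, apply Corollary \ref{nonamenable}.

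If $P$ is amenable, consider the subfactors that Proposition \ref{tower} attaches to the covariances $\psi^\sigma$ of Proposition \ref{bits}. Their factors are free products of the hyperfinite $II_1$-factor with $\LF$, and so are isomorphic to $\LF$ \cite{Dyk}.

Suppose that the subfactors for all $\sigma$ in a set $\Sigma$ are isomorphic to one subfactor $N\subseteq M$. Transport their tuples $(z_1,\ldots,z_r)$ to $N$. For distinct $\sigma,\sigma'\in\Sigma$, some $\Delta_{k_n,\eta_n}$ differs by at least $\eps/2$ on the two tuples. The tuples are therefore at distance at least $\eps/2$ from each other. Since $L^2(N)$ is separable, $\Sigma$ is countable. Hence the family meets continuum many isomorphism classes.
\end{proof}

\begin{remark}
The subfactor of \cite{KdySnd} has $\gamma\le1$. Indeed, its algebra $\cS$ sits inside that of Section 5 with the same filtration and trace, and $g(c)=1$ for small $c$. So none of the subfactors with $\gamma>1$ in Corollary \ref{nonamenable} is isomorphic to it.
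\end{remark}

\begin{remark}
Both invariants depend on there being infinitely many irreducible bimodules. We do not know whether a subfactor of $\LF$ of finite depth is determined by its planar algebra.
\end{remark}

\end{document}
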